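# Kostant's conjecture on $V(\rho)\otimes V(\rho)$ in finite and untwisted affine type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kostant conjectured that $V(\lambda)$ occurs in $V(\rho)\otimes V(\rho)$ for every dominant weight $\lambda\le 2\rho$. We prove this in types $B$, $C$ and $D$. Together with the known results in type $A$ and the exceptional types, this settles the conjecture for all semisimple Lie algebras. We then prove the analogous conjecture of Jeralds and Kumar for all untwisted affine Kac–Moody algebras. Both proofs use a general form of Cliff's splitting of a large tableau into an unconstrained part and a part belonging to a Levi subalgebra.

## 1. Introduction

Let $\mathfrak g$ be a complex semisimple Lie algebra or an untwisted affine Kac–Moody algebra. Let $V(\lambda)$ be the irreducible module with dominant integral highest weight $\lambda$, and let $\rho$ be the sum of the fundamental weights. Write $\lambda\le\mu$ if $\mu-\lambda$ is a nonnegative integer combination of simple roots. Every component $V(\lambda)$ of $V(\rho)\otimes V(\rho)$ satisfies $\lambda\le2\rho$. We study the converse:

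> **(K)** If $\lambda$ is dominant and $\lambda\le 2\rho$, then $V(\lambda)\subset V(\rho)\otimes V(\rho)$.

For semisimple $\mathfrak g$ this is Kostant's conjecture, first recorded in [BZ]. Kostant showed that $\bigwedge\mathfrak g$ is a sum of $2^{\operatorname{rank}\mathfrak g}$ copies of $V(\rho)\otimes V(\rho)$ [Ko], so (K) determines which irreducible modules occur in the exterior algebra. For affine $\mathfrak g$, (K) was conjectured by Jeralds and Kumar [JK].

### Previous results

* Berenstein and Zelevinsky proved (K) in type $A$ [BZ].
* The five exceptional types have been checked by computer, as reported in [CKM]; see also [BJ].
* Chirivì, Kumar and Maffei proved that $V(d\lambda)\subset V(d\rho)\otimes V(d\rho)$ whenever $d$ is a saturation factor for $\mathfrak g$ [CKM]. In types $B$ and $C$ one can take $d=2$ [BK, HS], but $1$ is not a saturation factor.
* In May 2026, Biswal and Jeralds listed types $B$, $C$ and $D$ as open [BJ]. A later preprint proves saturation for $\mathrm{Spin}(2n)$ [O]; combined with [CKM], it gives type $D$. This route cannot give types $B$ and $C$.
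* In the affine case, Jeralds and Kumar proved (K) for $A_n^{(1)}$, and proved it up to a saturation factor in the other untwisted types [JK].
* Particular families of components are constructed in [Bo] and [BP].

### New results

**Theorem A.** *Statement (K) holds in types $B_n$, $C_n$ and $D_n$.*

Types $B$ and $C$ are new. Our proof in type $D$ is independent of [O]. Adding type $A$ and the exceptional types gives the full conjecture.

**Corollary B.** *Let $\mathfrak g$ be any complex semisimple Lie algebra and let $\lambda$ be dominant. Then $V(\lambda)$ occurs in $V(\rho)\otimes V(\rho)$, equivalently in $\bigwedge\mathfrak g$, if and only if $\lambda\le2\rho$.*

**Theorem C.** *Statement (K) holds for every untwisted affine Kac–Moody algebra.*

Theorem C is new in every type other than $A_n^{(1)}$. We deduce it from (K) for the proper subdiagrams of the affine Dynkin diagram. The computer verification reported in [CKM] is used only for the exceptional types in Corollary B and Theorem C.

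### Method

To describe the crystal $B(\infty)$ in classical types, Cliff [Cl] writes a large tableau as $T_1\otimes T_2$. Here $T_1$ has one row. The first row of $T_2$ consists of $1$'s, so $T_2$ belongs to the crystal of a Levi subalgebra. The compatibility conditions between the two parts disappear, and each part can be treated separately.

Lemma 1 below is this splitting for an arbitrary Levi subalgebra, with no largeness assumption. It lets us construct a component of a tensor product in two stages, the second taking place inside the Levi subalgebra.

For Theorem A, we first remove some elementary components. The first stage then needs only one column or one spinor, and the second stage is a problem in type $A$. For Theorem C, the first stage takes place in a fundamental module, and the second is Kostant's conjecture in finite type.

## 2. Tools

Let $\alpha_i$ $(i\in I)$ be the simple roots and $e_i,f_i$ the Chevalley generators. For a subset $J\subset I$ of finite type, let $\mathfrak l_J$ be the corresponding Levi subalgebra, containing the whole Cartan subalgebra. Let $V_J(\lambda)$ be its irreducible module of highest weight $\lambda$, and put $Q_J^+=\sum_{j\in J}\mathbb Z_{\ge0}\alpha_j$. We abbreviate
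$$\lambda\in\nu\otimes\mu\iff V(\lambda)\subset V(\nu)\otimes V(\mu),$$
and define $\lambda\in\nu\otimes_J\mu$ in the same way for $\mathfrak l_J$.

Let $B(\mu)$ be the crystal of $V(\mu)$, with highest element $v_\mu$. We use Kashiwara's convention for tensor products, and call an element *highest* if every $\tilde e_i$ kills it.

We use the following standard facts, for $\mathfrak g$ and for $\mathfrak l_J$. See [Ka] for (T1), and [PRV, Ku] for the others.

**(T1)** In a tensor product of crystals $B(\mu)$, the highest elements of weight $\lambda$ count the components $V(\lambda)$. An element $c\otimes b$ is highest if and only if $c$ is highest and $\varepsilon_i(b)\le\langle\operatorname{wt}c,\alpha_i^\vee\rangle$ for all $i$.

**(T2)** For dominant weights, $\lambda\in\nu\otimes\mu$ if and only if there is a nonzero $w\in V(\mu)$ of weight $\lambda-\nu$ with $e_i^{\langle\nu,\alpha_i^\vee\rangle+1}w=0$ for all $i$. In the affine case this follows, as in finite type, from the presentation of $V(\nu)$ in [Kac, Corollary 10.4].

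**(T3)** In finite type, the dominant Weyl conjugate of $\nu+w\mu$ lies in $\nu\otimes\mu$, for $w$ in the Weyl group. We need only the elementary cases where $w$ is the longest element or $\nu+w\mu$ is already dominant.

**(T4)** In finite type, $\lambda\in\nu\otimes\mu$ and $\lambda'\in\nu'\otimes\mu'$ imply $\lambda+\lambda'\in(\nu+\nu')\otimes(\mu+\mu')$.

### 2.1. The splitting lemma

**Lemma 1.** *Let $\nu,\sigma,\tau$ be dominant, and suppose $\langle\sigma,\alpha_j^\vee\rangle=0$ for all $j\in J$. If*
$$\kappa\in\nu\otimes\sigma\qquad\text{and}\qquad\lambda\in\kappa\otimes_J\tau,$$
*then $\lambda$ is dominant and $\lambda\in\nu\otimes(\sigma+\tau)$.*

*Proof.* Let $B_J(\tau)=\{b\in B(\tau):\tau-\operatorname{wt}b\in Q_J^+\}$. This is the crystal of $V_J(\tau)$. For weight reasons, its elements are killed by $\tilde e_i$ for $i\notin J$. Hence every $\tilde e_i$ maps
$$X=B(\sigma)\otimes B_J(\tau)$$
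into $X\cup\{0\}$.

Suppose $c\otimes b\in X$ is highest. By (T1), $c=v_\sigma$ and $\varepsilon_j(b)=0$ for all $j\in J$, so $b=v_\tau$. Thus all of $X$ lies in the connected component of $v_\sigma\otimes v_\tau$, which is $B(\sigma+\tau)$.

By hypothesis there is $c\in B(\sigma)$ such that $v_\nu\otimes c$ is highest of weight $\kappa$. There is also $b\in B_J(\tau)$ of weight $\lambda-\kappa$ with $\varepsilon_j(b)\le\langle\kappa,\alpha_j^\vee\rangle$ for $j\in J$. Since $\varepsilon_i(b)=0$ for $i\notin J$, the element $v_\nu\otimes c\otimes b$ is highest. It has weight $\lambda$ and lies in $B(\nu)\otimes B(\sigma+\tau)$. ∎

Cliff's splitting corresponds to $J=I\setminus\{1\}$, with $\sigma$ a multiple of the first fundamental weight.

### 2.2. General linear algebras

A dominant weight of $\mathfrak{gl}_k$ will mean a weakly decreasing $k$-tuple of elements of $\frac12\mathbb Z$, all congruent modulo $\mathbb Z$. We write $\gamma\in\alpha\otimes_{\mathfrak{gl}}\beta$ for occurrence in a tensor product of $\mathfrak{gl}_k$-modules. This relation is preserved by *shifts*, which add $s$, $t$ and $s+t$ to all entries of $\alpha$, $\beta$ and $\gamma$ respectively.

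We write $a^\downarrow$ for the weakly decreasing rearrangement of a tuple $a$. We write $(1^p)$ for $p$ ones followed by as many zeros as needed.

The theorem of Berenstein and Zelevinsky [BZ] takes the following form.

**(BZ)** Let $\alpha=(s,s-1,\dots,s-k+1)$ with $s\in\frac12\mathbb Z$, and let $\gamma\in\mathbb Z^k$ be weakly decreasing. If the partial sums of $2\alpha-\gamma$ are nonnegative and its total sum is zero, then $\gamma\in\alpha\otimes_{\mathfrak{gl}}\alpha$.

The next lemma is well known. The analogous combination of the semigroup property with transposition is used for the Saxl conjecture in [LS].

**Lemma 2.** *Suppose $\gamma^p\in\alpha^p\otimes_{\mathfrak{gl}}\beta^p$ for $\mathfrak{gl}_{k_p}$, where $1\le p\le m$. Assume that all entries of all the $\alpha^p$ are congruent modulo $\mathbb Z$, and likewise for the $\beta^p$. Let $\alpha,\beta,\gamma$ be the concatenated tuples. Then $\gamma^\downarrow\in\alpha^\downarrow\otimes_{\mathfrak{gl}}\beta^\downarrow$.*

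*Proof.* After a common shift, all entries are positive integers. Littlewood–Richardson coefficients are invariant under transposing all three partitions. The transpose of $\alpha^\downarrow$ is the sum of the transposes of the $\alpha^p$, and similarly for $\beta$ and $\gamma$. Apply (T4) in a general linear algebra of sufficiently large rank. ∎

## 3. Tensoring with one column

In types $B_n$, $C_n$, $D_n$ we use the standard basis $\mathbf e_1,\dots,\mathbf e_n$. Thus $\alpha_i=\mathbf e_i-\mathbf e_{i+1}$ for $i<n$, and $\alpha_n$ is $\mathbf e_n$, $2\mathbf e_n$ or $\mathbf e_{n-1}+\mathbf e_n$ respectively. Shorter tuples are regarded as weights by appending zeros.

In this section, either $\mathfrak g$ has type $C_n$ and $1\le N\le n$, or $\mathfrak g$ has type $D_n$ and $1\le N\le n-1$. The crystal of the vector representation has letters $i$ and $\bar\imath$, of weights $\mathbf e_i$ and $-\mathbf e_i$. We use the following part of the Kashiwara–Nakashima description of columns [KN, Propositions 4.3.2 and 6.3.2], also recalled in [Cl, §§4, 6].

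**(KN)** Let $A,A'\subset\{1,\dots,N\}$ satisfy $|A|+|A'|=N$ and
$$|A\cap[1,p]|+|A'\cap[1,p]|\le p\qquad\text{for all }p\in A\cap A'.$$
Take the letters $i$ $(i\in A)$ in increasing order of $i$, followed by the letters $\bar\imath$ $(i\in A')$ in decreasing order of $i$. Their tensor product lies in the copy of $B((1^N))$ generated by $1\otimes2\otimes\cdots\otimes N$.

**Lemma 3.** *Let $a_1,\dots,a_N$ be positive integers and let $s\in\{-1,0,1\}^N$. Suppose that $Z=\{i:s_i=0\}$ can be partitioned into pairs $\{i,j\}$ with $a_i\ne a_j$. Then*
$$(a+s)^\downarrow\in a^\downarrow\otimes(1^N).$$

*Proof.* Suppose $a_i>a_j$ but $a_i+s_i<a_j+s_j$. Then $a_i=a_j+1$, $s_i=-1$ and $s_j=1$. Replace $s_i$ and $s_j$ by zero. This preserves both $(a+s)^\downarrow$ and the hypothesis, and it enlarges $Z$. After finitely many such replacements, we can renumber so that $a$ and $a+s$ are both weakly decreasing.

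Call a maximal interval of indices on which $a$ is constant a *level*. On each level, $s$ is weakly decreasing. Write $|Z|=2d$. By hypothesis, each level contains at most $d$ elements of $Z$.

We split $Z$ into two sets $Z^+$ and $Z^-$ of size $d$ such that:

1. within each level, the elements of $Z^+$ precede those of $Z^-$;
2. $|Z^+\cap[1,p]|\le|Z^-\cap[1,p]|$ for every $p$.

Begin by putting the first $d$ elements of $Z$ in $Z^-$ and the last $d$ in $Z^+$. If no level meets both sets, we are done. Otherwise exactly one level does. Suppose $k$ elements of $Z$ come before this level and $l$ come after it. The level contains $2d-k-l\le d$ elements of $Z$, so it contains $d-l\le k$ elements of $Z^+$. Reassign the labels inside this level so that the elements of $Z^+$ come first. Then (1) holds. Condition (2) still holds, because the $k$ earlier elements all lie in $Z^-$.

Put
$$A=\{i:s_i=1\}\cup Z^+,\qquad A'=\{i:s_i=-1\}\cup Z^+.$$
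For $p\le N$ we have
$$|A\cap[1,p]|+|A'\cap[1,p]|=p+|Z^+\cap[1,p]|-|Z^-\cap[1,p]|\le p,$$
with equality for $p=N$. So (KN) gives an element $z_1\otimes\cdots\otimes z_N$ of $B((1^N))$ of weight $s$.

The vector representation is minuscule. By (T1), $v_a\otimes z_1\otimes\cdots\otimes z_N$ is therefore highest provided that all the weights $a+\operatorname{wt}z_1+\dots+\operatorname{wt}z_m$ are dominant.

By (1), $A$ meets each level in an initial segment. Hence $a^+=a+\sum_{i\in A}\mathbf e_i$ is a partition. The weights in question are obtained by adding the vertical strip $a^+/a$ from top to bottom, and then removing the vertical strip $a^+/(a+s)$ from bottom to top. All of them are partitions, and hence dominant. ∎

## 4. Proof of Theorem A

We have $\rho_i=n-i+r$, where $r=\frac12,1,0$ in types $B,C,D$ respectively. Let $\lambda\le2\rho$ be dominant. Since $V(\rho)$ is self-dual, we may assume $\lambda\ne0$. In type $D$, the diagram automorphism lets us assume $\lambda_n\ge0$. Thus $\lambda$ is a partition.

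Every positive root has nonnegative partial sums. Hence
$$\Delta_j:=\sum_{i\le j}(2\rho_i-\lambda_i)\ge0\qquad(0\le j\le n).$$
In types $C$ and $D$, every root has even coordinate sum, so $|\lambda|=\sum\lambda_i$ is even.

We distinguish two cases.

* **Spin case:** type $B$, or type $D$ with $\lambda_n>0$. Put $N=n$.
* **Column case:** type $C$, or type $D$ with $\lambda_n=0$. Let $N$ be the number of nonzero parts of $\lambda$.

We will construct decompositions $\rho=\xi+\pi$ and $\lambda=\theta+2\eta$ into dominant weights such that
$$2\eta\in\pi\otimes\pi\qquad\text{and}\qquad\theta\in\xi\otimes\xi.\tag{4.1}$$
The theorem then follows from (T4).

### Step 1. Cutting $\lambda$ into blocks

For an interval $P$ of indices and a tuple $x$, write $x_P$ for the restriction of $x$ to $P$.

**Lemma 4.** *There are a partition of $\{1,\dots,N\}$ into intervals, called blocks, and numbers $x_i\in r+\mathbb Z$ and $u_i\in\{0,1\}$ $(1\le i\le N)$, with the following properties.*

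(a) *$x_i\le\rho_i$, with equality if the block of $i$ has more than one element.*

(b) *$\lambda_P\in x_P\otimes_{\mathfrak{gl}}(x-u)_P$ for every block $P$.*

(c) *$2\min x_P-1\le\lambda_i\le2\max x_P$ for every block $P$ and every $i\in P$.*

(d) *All $x_i$ are positive, except that $x_n=0$ in the spin case of type $D$.*

*Proof.* Call $j\in\{0,\dots,N\}$ a *cut* if $\Delta_j\le\Delta_l$ for all $j\le l\le N$. Both $0$ and $N$ are cuts. The blocks are the intervals $P=\{p+1,\dots,q\}$, where $p<q$ are consecutive cuts.

Fix a block, and put
$$k=q-p,\qquad d_j=\Delta_{p+j}-\Delta_p,\qquad E=d_k.$$
We claim that
$$d_j\ge E\ge0\qquad(1\le j\le k).\tag{4.2}$$
We have $E\ge0$ because $p$ is a cut. The minimum of $\Delta$ on $[p+j,N]$ is attained at a cut $l$, and necessarily $l\ge q$. So $\Delta_{p+j}\ge\Delta_l\ge\Delta_q$, which proves (4.2).

*Suppose $k=1$*, say $P=\{i\}$. Then $0\le\lambda_i\le2\rho_i$. There is a unique expression
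$$\lambda_i=2x_i-u_i,\qquad x_i\in r+\mathbb Z,\quad u_i\in\{0,1\}.$$
Here $x_i$ is the least element of $r+\mathbb Z$ with $2x_i\ge\lambda_i$, so $x_i\le\rho_i$. Properties (b) and (c) are immediate.

*Suppose $k\ge2$.* Put $x_P=\rho_P$. By (4.2),
$$\lambda_{p+1}=2\rho_{p+1}-d_1\le2\rho_{p+1}-E,\qquad\lambda_q=2\rho_q+d_{k-1}-E\ge2\rho_q.$$
This proves (c). It also gives
$$2k\rho_{p+1}-k(k-1)-E=\sum_{i\in P}\lambda_i\le k\lambda_{p+1}\le2k\rho_{p+1}-kE.$$
Thus $(k-1)E\le k(k-1)$, that is, $E\le k$.

We can therefore form the weakly decreasing $k$-tuple $\gamma=\lambda_P+(1^E)$. The partial sums of $2x_P-\gamma$ are $d_j-\min(j,E)$. They are nonnegative by (4.2), and the last is zero. By (BZ), $\gamma\in x_P\otimes_{\mathfrak{gl}}x_P$. Pieri's rule for $\mathfrak{gl}_k$ now gives
$$V(\lambda_P)\subset V(\gamma)\otimes\Big(\bigwedge\nolimits^E\mathbb C^k\Big)^*\subset V(x_P)\otimes V(x_P)\otimes\Big(\bigwedge\nolimits^E\mathbb C^k\Big)^*.$$
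Every component of the product of the last two factors has highest weight $x_P-u_P$ with $u_P\in\{0,1\}^k$. Some choice of $u_P$ therefore satisfies (b).

Finally we check (d). If $\{i\}$ is a block, then $2x_i\ge\lambda_i\ge0$. This forces $x_i>0$, because $x_i\in\frac12+\mathbb Z$ in type $B$, and $\lambda_i>0$ in types $C$ and $D$. In a longer block $x_i=\rho_i$, which is positive unless $i=n$ in type $D$. In the spin case of type $D$ we have $x_n\le\rho_n=0$, so $n$ lies in a longer block and $x_n=0$. ∎

Summing coordinates in (b) gives $|\lambda|=2\sum x_i-\sum u_i$. Consequently,
$$\sum_i u_i\ \text{ is even in types }C\text{ and }D.\tag{4.3}$$

### Step 2. Coupling indices

This step arranges the hypothesis of Lemma 3. In the spin case it is not needed, and we put $t_i=0$ for all $i$.

In the column case, for each integer $z$, consider the indices $i$ with $x_i=z$ and $u_i=1$. Group them into disjoint *couples*, leaving at most one index *unmatched*. Put $t_i=1$ if $i$ is the smaller member of a couple, and $t_i=0$ otherwise. The unmatched indices have pairwise distinct values $x_i$, and their number is even by (4.3).

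If $i<j$ form a couple, then $x_i=x_j\le\rho_j\le\rho_i-1$. By Lemma 4(a), $\{i\}$ is then a block. So in both cases we have, for all indices $i$ and all blocks $P$,
$$x_i+t_i\le\rho_i,\qquad\lambda_P\in(x+t)_P\otimes_{\mathfrak{gl}}(x-u-t)_P.\tag{4.4}$$

### Step 3. Closing the gaps

For $1\le i\le N$, define
$$h_i=\#\bigl\{z\in r+\mathbb Z:\ 0<z<x_i,\ z\notin\{x_1,\dots,x_N\}\bigr\},\qquad y_i=x_i-h_i.$$
These numbers have three properties.

* As functions of $x_i$, the number $h_i$ is weakly increasing and $y_i$ is strictly increasing. Also $y_i>0$ if $x_i>0$, and $y_i=0$ if $x_i=0$.
* The positive values of $y$ form an initial segment of the positive elements of $r+\mathbb Z$.
* The number $h_i$ is constant on each block, because $x$ takes consecutive values there.

Put
$$a=y+t,\qquad b=y-u-t,\qquad c=(\lambda_1,\dots,\lambda_N)-2h,$$
$$\xi=a^\downarrow,\qquad\zeta=b^\downarrow,\qquad\theta=c^\downarrow,\qquad\eta=h^\downarrow.$$
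Shifting (4.4) on each block gives $c_P\in a_P\otimes_{\mathfrak{gl}}b_P$. By Lemma 2,
$$\theta\in\xi\otimes_{\mathfrak{gl}}\zeta\qquad\text{for }\mathfrak{gl}_N.\tag{4.5}$$

Suppose $h_i>h_j$, where $i$ lies in the block $P$ and $j$ in the block $P'$. Then every value of $x$ on $P$ exceeds every value on $P'$. Hence $\min y_P\ge\max y_{P'}+1$. Using Lemma 4(c), we obtain
$$a_i\ge y_j+1\ge a_j,\qquad c_i\ge2\min y_P-1>2\max y_{P'}\ge c_j.$$
So $c$ and $h$ can be sorted by a common permutation, and so can $a$ and $h$. Therefore
$$\theta+2\eta=(c+2h)^\downarrow=\lambda,\qquad\xi+\eta=(x+t)^\downarrow.$$

Append zeros to obtain $n$-tuples, and put $\pi=\rho-\xi$. Since $\rho$ is decreasing, (4.4) gives $\xi_i+\eta_i\le\rho_i$ for all $i$. Thus $\pi_i\ge\eta_i\ge0$.

Every value of $y$ is a value of $a$, since $t$ vanishes on the larger member of each couple. Also $a_i\in\{y_i,y_i+1\}$. So the positive values of $a$ again form an initial segment of the positive elements of $r+\mathbb Z$. It follows that $\xi_i-\xi_{i+1}\in\{0,1\}$ for all $i<n$. Hence $\pi$ is a partition, and its diagram contains that of $\eta$. In type $D$, moreover, $\pi_n=0$.

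Consider a column of $\pi$, of length $p$, and the corresponding column of $\eta$, of length $q$ with $0\le q\le p$. The weight
$$\mathbf e_1+\dots+\mathbf e_q-\mathbf e_{q+1}-\dots-\mathbf e_p$$
is Weyl conjugate to $(1^p)$; in type $D$ this uses $p<n$. By (T3), $2(1^q)\in(1^p)\otimes(1^p)$. Adding over all columns by (T4) gives $2\eta\in\pi\otimes\pi$. This is the first half of (4.1).

### Step 4. Applying the splitting lemma

It remains to prove $\theta\in\xi\otimes\xi$. Put $J=\{1,\dots,N-1\}$, so that $\mathfrak l_J=\mathfrak{gl}_N\oplus\mathbb C^{n-N}$. Define
$$\sigma=\begin{cases}(\frac12,\dots,\frac12)&\text{in the spin case},\\ (1^N)&\text{in the column case},\end{cases}\qquad\tau=\xi-\sigma,\qquad\kappa=\zeta+\sigma.$$
Then $\langle\sigma,\alpha_j^\vee\rangle=0$ for $j\in J$. Shifting (4.5) gives $\theta\in\kappa\otimes_J\tau$. By Lemma 1 with $\nu=\xi$, it suffices to show that $\tau$ is dominant and that $\kappa\in\xi\otimes\sigma$.

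**Spin case.** In type $B$ we have $\xi_n=\frac12$. In type $D$ we have $(\xi_{n-1},\xi_n)=(1,0)$, by Lemma 4(d) and Step 3. In either case $\tau$ is dominant.

Since $a_i-1\le b_i\le a_i$, and sorting preserves coordinatewise inequalities, we have $\zeta=\xi-u'$ with $u'\in\{0,1\}^n$. Moreover $\sum u'_i=\sum u_i$, which is even in type $D$ by (4.3). So $\sigma-u'$ is Weyl conjugate to $\sigma$.

The tuple $\kappa=\xi+(\sigma-u')$ is weakly decreasing because $\zeta$ is. In type $B$ we have $\kappa_n=1-u'_n\ge0$. In type $D$ we have $\kappa_{n-1}+\kappa_n=2-u'_{n-1}-u'_n\ge0$. Thus $\kappa$ is dominant, and (T3) gives $\kappa\in\xi\otimes\sigma$.

**Column case.** All the $a_i$ are positive integers, so $\tau$ is a partition and hence dominant. Define
$$s_i=\begin{cases}1&\text{if }u_i=0,\\0&\text{if }i\text{ is unmatched},\\-1&\text{if }i\text{ belongs to a couple}.\end{cases}$$
If $i$ is not in a couple, then $a_i+s_i=b_i+1$. If $i<j$ form a couple with $y_i=y_j=z$, then
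$$(a_i+s_i,\ a_j+s_j)=(z,\ z-1)=(b_j+1,\ b_i+1).$$
Hence $(a+s)^\downarrow=\kappa$. By Step 2, the indices with $s_i=0$ are even in number and have pairwise distinct values $a_i=y_i$. Lemma 3 gives $\kappa\in\xi\otimes\sigma$.

This proves (4.1), and with it Theorem A. ∎

**Example.** In type $C_4$ we have $\rho=(4,3,2,1)$. Take $\lambda=(7,3,3,3)$. The blocks are $\{1\}$, $\{2\}$, $\{3,4\}$, with $x=(4,2,2,1)$ and $u=(1,1,0,0)$. The construction gives
$$\pi=(1,1,0,0),\quad\eta=(1,0,0,0),\quad\xi=(3,2,2,1),\quad\theta=(5,3,3,3).$$
The column $2\otimes3\otimes4\otimes\bar3$ leads from $\xi$ to $\kappa=(3,3,2,2)$, and $\theta\in\kappa\otimes_{\mathfrak{gl}}(2,1,1,0)$.

**Proof of Corollary B.** Statement (K) holds for a direct sum if it holds for each simple summand. It holds in type $A$ by [BZ], in types $B,C,D$ by Theorem A, and in types $G_2,F_4,E_6,E_7,E_8$ by the verification reported in [CKM]. The assertion about $\bigwedge\mathfrak g$ follows from [Ko]. ∎

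## 5. Proof of Theorem C

Let $\mathfrak g$ be untwisted affine. Write $\delta=\sum_{i\in I}m_i\alpha_i$ for the minimal positive imaginary root, $h^\vee$ for the dual Coxeter number, and $(\cdot|\cdot)$ for the normalized invariant form. We normalize the fundamental weights $\Lambda_i$ to vanish on the derivation; other choices only twist the modules by characters. Then $(\rho|\rho)>0$.

Let $\lambda=2\rho-\beta$ be dominant, where $\beta=\sum\beta_i\alpha_i$ with $\beta_i\in\mathbb Z_{\ge0}$.

### Step 1. Reduction modulo $\delta$

This reduction is due to Jeralds and Kumar [JK]. We recall its proof.

The Goddard–Kent–Olive construction [KRR, Lecture 10] gives Virasoro operators $L_k$ on $V(\rho)\otimes V(\rho)$. The operator $L_k$ has weight $k\delta$ and commutes with $[\mathfrak g,\mathfrak g]$. We have $[L_1,L_{-1}]=2L_0$, and $L_1$ is adjoint to $L_{-1}$ for a positive definite Hermitian form. On a component $V(\mu)$, the operator $L_0$ acts by
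$$\ell(\mu)=\frac{3(\rho|\rho)}{2h^\vee}-\frac{(\mu|\mu+2\rho)}{6h^\vee}.$$
For dominant $\mu\le2\rho$,
$$8(\rho|\rho)-(\mu|\mu+2\rho)=(2\rho-\mu\,|\,\mu+4\rho)\ge0.$$
Hence $\ell(\mu)\ge(\rho|\rho)/(6h^\vee)>0$. If $w$ is a highest weight vector of weight $\mu$, then
$$\|L_{-1}w\|^2=\|L_1w\|^2+2\ell(\mu)\|w\|^2>0.$$
So $\mu\in\rho\otimes\rho$ implies $\mu-\delta\in\rho\otimes\rho$.

We may therefore assume that $\beta_i<m_i$ for some $i$. Choose $i$ minimizing $\beta_i/m_i$, and put
$$p=\beta_i<m_i,\qquad J=I\setminus\{i\}.$$
The set $J$ is of finite type, and $\rho$ restricts to the Weyl vector of $[\mathfrak l_J,\mathfrak l_J]$. Corollary B therefore gives
$$x\in\rho\otimes_J\rho\quad\text{whenever $x$ is $J$-dominant and }2\rho-x\in Q_J^+.\tag{5.1}$$

If $p=0$, then $\lambda\in\rho\otimes_J\rho$, and Lemma 1 with $\sigma=0$ finishes the proof. From now on $0<p<m_i$.

### Step 2. A Levi submodule of $V(\Lambda_i)$

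Let $R$ be the set of roots whose $\alpha_i$-coefficient is $p$. It is finite, and it consists of real roots because $m_i\nmid p$. It is nonempty, since $\delta$ is a sum of simple roots all of whose partial sums are roots.

Let $v$ be a highest weight vector of $V(\Lambda_i)$, and put
$$M=\sum_{\gamma\in R}\mathfrak g_{-\gamma}\,v.$$
The line $\mathbb Cv$ is stable under $\mathfrak l_J$, so $M$ is a finite-dimensional $\mathfrak l_J$-module. It is nonzero because $\langle\Lambda_i,\gamma^\vee\rangle>0$ for $\gamma\in R$.

**Lemma 5.** $e_i^2M=0$.

*Proof.* For $\gamma\in R$ and $X\in\mathfrak g_{-\gamma}$ we have $e_i^2Xv=Yv$, where $Y=(\operatorname{ad}e_i)^2X$. The weight $2\alpha_i-\gamma$ of $Y$ is nonzero. If $p\le2$, then $Y$ is zero, a positive root vector, or a root vector of $\mathfrak l_J$. In each case $Yv=0$.

Suppose $p\ge3$. Then $m_i\ge4$, so $\mathfrak g$ has type $E_7^{(1)}$, $E_8^{(1)}$ or $F_4^{(1)}$. If $Y\ne0$, then $\gamma-2\alpha_i$ is a root, and it is real because $0<p-2<m_i$. Also $\gamma\not\equiv\alpha_i$ modulo $\delta$, because $1<p<m_i$. Reducing modulo $\delta$, we obtain an $\alpha_i$-string containing three roots of the underlying finite root system.

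This forces type $F_4^{(1)}$, with $\alpha_i$ short and $\gamma$ long. Then $m_i=4$ and $p=3$. But every long root of $F_4^{(1)}$ has even coefficients at the short simple roots. Hence $Y=0$. ∎

Choose an irreducible $\mathfrak l_J$-submodule $M_0\subset M$. Then $M_0\cong V_J(\Lambda_i-\gamma)$ for some $\gamma\in R$, and $-\gamma$ is $J$-dominant.

### Step 3. Applying the finite-type result

**Lemma 6.** *Let $x^+$ be the $J$-dominant conjugate of $\lambda+\gamma$ under the Weyl group of $\mathfrak l_J$. Then $2\rho-x^+\in Q_J^+$.*

*Proof.* We first show that $x=\lambda+\gamma$ satisfies
$$2\rho-x\in Q_J^+,\qquad\langle x,\alpha^\vee\rangle\ge-2\ \text{ for every positive root $\alpha$ of }\mathfrak l_J.\tag{5.2}$$

Write
$$2\rho-x=\beta-\gamma=\Big(\beta-\frac p{m_i}\delta\Big)+\Big(\frac p{m_i}\delta-\gamma\Big).$$
Both summands lie in the real span of the $\alpha_j$ with $j\in J$. The first has nonnegative coefficients by the choice of $i$. The second is $J$-dominant, so it has nonnegative coefficients because the inverse of a Cartan matrix of finite type has nonnegative entries. Since $\beta-\gamma$ lies in the root lattice, the first condition follows.

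For the second condition, $\langle\lambda,\alpha^\vee\rangle\ge0$. Also $\langle\gamma,\alpha^\vee\rangle\ge-2$, unless $\mathfrak g$ has type $G_2^{(1)}$ and $\alpha$ is short.

In that remaining case the coefficients of $\delta$ along the diagram are $1,2,3$, and the last node is the short one. This node must lie in $J$, and $m_i>1$. So $i$ is the middle node, $J$ has type $A_1\times A_1$, and $\alpha$ is simple. Then
$$\langle x,\alpha^\vee\rangle=2-\langle\beta-\gamma,\alpha^\vee\rangle$$
is even. It is at least $-3$, and hence at least $-2$. This proves (5.2).

Now let $x$ be any weight satisfying (5.2) that is not $J$-dominant. Choose $j\in J$ with $\langle x,\alpha_j^\vee\rangle=-c$, where $c\in\{1,2\}$. If $q$ is the coefficient of $\alpha_j$ in $2\rho-x$, then
$$2q\ge\langle2\rho-x,\alpha_j^\vee\rangle=2+c.$$
Thus $q\ge2\ge c$, so the reflected weight $x+c\alpha_j$ satisfies the first condition of (5.2). It also satisfies the second, because it pairs positively with $\alpha_j^\vee$ and the reflection permutes the other positive roots of $\mathfrak l_J$.

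Each such reflection lowers the height of $2\rho-x$. After finitely many we reach $x^+$. ∎

By Lemma 6 and (5.1), $x^+\in\rho\otimes_J\rho$. The lowest weight of $V_J(-\gamma)^*$ is $\gamma$, so (T3) gives
$$V_J(x^+)\subset V_J(\lambda)\otimes V_J(-\gamma)^*.$$
By duality, and because $\Lambda_i$ is a character of $\mathfrak l_J$,
$$V_J(\lambda)\subset V_J(x^+)\otimes V_J(-\gamma)\subset V_J(\rho)\otimes M_0\otimes V_J(\rho-\Lambda_i).$$
Hence there is a weight $\kappa$ with
$$V_J(\kappa)\subset V_J(\rho)\otimes M_0,\qquad\lambda\in\kappa\otimes_J(\rho-\Lambda_i).\tag{5.3}$$

### Step 4. Applying the splitting lemma

By (5.3) and (T2) for $\mathfrak l_J$, there is a nonzero $w\in M_0\subset V(\Lambda_i)$ of weight $\kappa-\rho$ with $e_j^2w=0$ for all $j\in J$. Lemma 5 gives $e_i^2w=0$ as well. By $\mathfrak{sl}_2$-theory, $\langle\kappa-\rho,\alpha_i^\vee\rangle\ge-1$, so $\kappa$ is dominant for $\mathfrak g$. Now (T2) for $\mathfrak g$ gives $\kappa\in\rho\otimes\Lambda_i$.

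Finally, apply Lemma 1 with $\nu=\rho$, $\sigma=\Lambda_i$ and $\tau=\rho-\Lambda_i$. By (5.3), it yields $\lambda\in\rho\otimes\rho$. This proves Theorem C. ∎
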